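\documentclass[12pt, a4paper]{article}

\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage{enumerate}
\usepackage{sectsty}
\usepackage{hyperref}
\sectionfont{\centering\fontsize{15}{15}\selectfont}

\newtheorem{thr}{Theorem}[section]
\newtheorem{df}[thr]{Definition}
\newtheorem{pp}[thr]{Proposition}
\newtheorem{lm}[thr]{Lemma}
\newtheorem{cor}[thr]{Corollary}
\newtheorem{rmk}[thr]{Remark}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Chow}{\operatorname{Chow}}
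\newcommand{\crys}{\mathrm{crys}}

\begin{document}

\begin{center}
    \Large\textsc{$K$-Equivalence in Positive and Mixed Characteristic}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\setcounter{section}{-1}

\begin{abstract}
We prove that $K$-equivalent regular schemes over a field or an excellent Dedekind domain have the same class in the completed Grothendieck ring. In particular, $K$-equivalent regular arithmetic schemes have the same zeta function, however bad their reduction. The proof uses no integration, no arcs and no resolution of singularities. For schemes of dimension $n$ it involves only subschemes of dimension at most $n-2$ and ruled divisors. We deduce that $K$-equivalent smooth projective varieties of dimension at most five over a perfect field of characteristic $p$ have the same Hodge numbers and the same crystalline cohomology, torsion included. In dimension $n$, the same holds if varieties of dimension at most $n-2$ have smooth projective birational models.
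\end{abstract}

\section{Introduction}

Batyrev \cite{Ba} and Wang \cite{Wa1} used $p$-adic integration to compare the Betti numbers of birational minimal models. Motivic integration was invented to prove the following refinement (see also \cite{It}).

\begin{thr}[{\cite{Ko}, \cite{DL}}]\label{thrK}
    Two $K$-equivalent smooth projective varieties over $\C$ have the same Hodge numbers.
\end{thr}

We are interested in the arithmetic analogues of this theorem. For smooth models over the ring of integers $\O$ of a $p$-adic field, Lee \cite{Le} showed that suitable $p$-adic norms on pluricanonical spaces detect $K$-equivalence on rational points. Here we ask what $K$-equivalence in turn forces on the special fibers. Integration leaves two things out of sight. First, an $\O$-point of a regular model never passes through a point where the model fails to be smooth, so the integrals do not count such points. Second, point counts determine neither Hodge numbers nor crystalline torsion in characteristic $p$.

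Let $B$ be the spectrum of a field or of an excellent Dedekind domain, such as $\Z$ or $\O$. All schemes will be separated and of finite type over $B$. A regular integral scheme $X$ is a local complete intersection over $B$, so it has a canonical line bundle $\omega_X=\det L_{X/B}$.

\begin{df}\label{dfK}
    Two regular integral schemes $X$ and $X'$ are $K$-equivalent if there are a normal integral scheme $Y$ and proper birational morphisms $\phi\colon Y\to X$, $\phi'\colon Y\to X'$ such that the generic identification of $\phi^*\omega_X$ with ${\phi'}^*\omega_{X'}$ extends to an isomorphism on $Y$.
\end{df}

We do not ask $Y$ to be regular. By the negativity lemma, which holds for excellent schemes \cite{BMP}, birational regular projective $B$-schemes with relatively nef canonical bundles are $K$-equivalent. This covers birational Calabi--Yau varieties in every characteristic.

Our first result holds in every dimension (cf.~Theorem~\ref{thrzeta}).

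\begin{thr}\label{thrA}
    Let $X$ and $X'$ be $K$-equivalent regular schemes over $B$. Then $[X]=[X']$ in the dimensional completion of $K_0(\mathrm{Sch}_B)[\LL^{-1}]$. The fibers of $X$ and $X'$ over any closed point with finite residue field have the same zeta function. For $B=\Spec\Z$, we thus have $\zeta(X,s)=\zeta(X',s)$.
\end{thr}

For smooth schemes, statements of this kind follow from $p$-adic or motivic integration; see \cite{Ba}, \cite{Wa1}, \cite{DL}, \cite{NS}, \cite{Za}, \cite{CMI}. In Theorem~\ref{thrA} the fibers may be singular and even non-reduced.

For the second result, let $k$ be a perfect field of characteristic $p>0$, let $W=W(k)$, and consider the condition
\begin{itemize}
    \item[$(\mathrm{R}_m)$] every integral $k$-variety of dimension at most $m$ is birational to a smooth projective variety.
\end{itemize}
It holds for $m\le 3$ by Cossart and Piltant \cite{CP}. We prove the following (cf.~Theorem~\ref{thrmot} and Corollary~\ref{corcoh}).

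\begin{thr}\label{thrB}
    Let $X$ and $X'$ be $K$-equivalent smooth projective varieties of dimension $n$ over $k$. Suppose that $n\le 5$, or more generally that $(\mathrm{R}_{n-2})$ holds. Then, for all $a$, $b$, $i$,
    \[h^b(X,\Omega_X^a)=h^b(X',\Omega_{X'}^a),\qquad H^i_\crys(X/W)\cong H^i_\crys(X'/W)\]
    as $W$-modules, and the torsion-free quotients are isomorphic as $F$-crystals.
\end{thr}

The closest earlier result is due to Annala, Satriano and Sundbo, who obtained the equality of Hodge numbers and of crystalline cohomology groups for birational Calabi--Yau fourfolds \cite[Theorems~A.5, A.6]{ASS}. For threefolds, see also \cite[Lemma~6.7]{BCCO}. Zargar \cite{Za} developed integration for motives in which $p$ is inverted; this loses the invariants considered here.

The usual proof of Theorem~\ref{thrK} assigns virtual Hodge numbers to constructible subsets of jet schemes. In characteristic $p$, the known constructions of such numbers need resolution of singularities, and jet schemes have dimension much larger than $n$. Theorem~\ref{thrB} needs only the weakest form of resolution, and only in dimension $n-2$. Perry and Schreieder have announced resolution when $p$ is large in terms of the dimension \cite{PS}; granting this, Theorem~\ref{thrB} applies in every dimension for $p$ large. We have not been able to remove the hypothesis for $n\ge6$. We also do not prove Wang's conjecture \cite{Wa2} that the Chow motives are isomorphic: Theorem~\ref{thrmot} is an equality in a completed Grothendieck group.

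The main idea is to compare $X$ and $X'$ one divisorial valuation at a time, in increasing order of log discrepancy. We cut the two exceptional loci into pieces, each carrying a volume and a unique valuation of least log discrepancy. $K$-equivalence pairs off the pieces for which this least value is smallest. After one blow-up on each side, two paired pieces agree generically, and their generic parts cancel. What remains has larger log discrepancy and hence smaller volume. The birational map is never resolved.

The volume of a piece is the familiar local term of a stringy invariant, and its invariance under a blow-up is the standard computation (see \cite{Ve}). Extracting a valuation by blowing up its centers is Zariski's method. The passage from Grothendieck groups to torsion rests on the weight complexes of Gillet--Soul\'e \cite{GS} and Bondarko \cite{Bo}; over $\C$, compare \cite{SS}.

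The paper is organized as follows. In Section~\ref{secchart}, we define charts and their volumes. In Section~\ref{secmatch}, we carry out the cancellation. In Section~\ref{seczeta}, we prove Theorem~\ref{thrA}, and in Section~\ref{seccoh}, we prove Theorem~\ref{thrB}.

\section{Charts and their volumes}\label{secchart}

Locally closed subsets are given their reduced structure, and products are taken over $B$. For an integral scheme $Z$ whose generic point lies over $b\in B$, put
\[\delta(Z)=\operatorname{trdeg}\bigl(\kappa(Z)/\kappa(b)\bigr)+\dim\overline{\{b\}}.\]
In general, $\delta(Z)$ is the maximum over the irreducible components. Over a field or over $\Z$, this is the dimension of $Z$. By the dimension formula, an integral closed subscheme $S$ of codimension $c$ in an integral scheme $Y$ satisfies $\delta(S)=\delta(Y)-c$.

Fix a regular integral scheme $X$ with $\delta(X)=n$. A \emph{model} is a regular integral scheme with the same function field as $X$. It need not be proper over anything.

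Let $f\colon Y_1\to Y$ be a birational morphism of models. The complex $L_{Y_1/Y}$ is locally given by a square matrix. Its determinant defines an effective divisor $K_{Y_1/Y}$, and $\omega_{Y_1}=f^*\omega_Y(K_{Y_1/Y})$. These divisors satisfy the chain rule. If $f$ is the blow-up of a regular center of codimension $c$, with exceptional divisor $E$, then $K_{Y_1/Y}=(c-1)E$.

By a \emph{valuation} we mean a normalized discrete valuation $v$ of the function field whose ring is the local ring of a prime divisor on some model $Z$. If $v$ has a center on a model $Y$, this center is unique. After shrinking $Z$ we then have a morphism $Z\to Y$, and we set $A_Y(v)=1+v(K_{Z/Y})$. Thus $A_Y(v)\ge1$. For a birational morphism $Y\to X$ we have
\begin{equation}\label{eqchain}
    A_X(v)=A_Y(v)+v(K_{Y/X}).
\end{equation}

\begin{df}
    A chart $\cc$ over $X$ consists of a model $Y$ with a birational morphism to $X$, functions $x_1,\ldots,x_c\in\O(Y)$ with $c\ge1$, and integers $b_1,\ldots,b_c\ge1$, called weights, such that
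    \begin{enumerate}[(i)]
        \item the scheme $S=V(x_1,\ldots,x_c)$ is regular, integral and of codimension $c$;
        \item $K_{Y/X}=\sum_i(b_i-1)\dv(x_i)$.
    \end{enumerate}
    We call $S$ the stratum of $\cc$ and $d(\cc)=\sum_i b_i$ its depth. We write $\Val(\cc)$ for the set of valuations whose center on $Y$ exists and lies in $S$.
\end{df}

We use two operations, each of which replaces a chart by finitely many charts.

\medskip\noindent\textbf{Cutting.} Let $Y^\circ\subseteq Y$ be an open subset meeting $S$. Restriction gives a chart with stratum $S\cap Y^\circ$ and the same weights.

Let $t$ be a generic point of the closed set $Z=S\setminus Y^\circ$. Since $S$ is regular, $x_1,\ldots,x_c$ extend to a regular system of parameters $x_1,\ldots,x_{c'}$ of $\O_{Y,t}$, with $c'>c$. The regular locus of $\overline{\{t\}}$ is open, by excellence. So on a small neighborhood of $t$ these functions cut out $Z$ and define a chart with weights $b_1,\ldots,b_c,1,\ldots,1$. By Noetherian induction, $Z$ is the disjoint union of the strata of finitely many such charts. All of them have depth greater than $d(\cc)$.

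The same construction, with $Y=X$ and $c=0$, decomposes any proper closed subset of $X$ into strata of charts with all weights equal to $1$.

\medskip\noindent\textbf{Blowing up.} Put $d=d(\cc)$. The exceptional divisor of the blow-up of $Y$ along $S$ is $S\times\PP^{c-1}$, with homogeneous coordinates $x_1,\ldots,x_c$. For a proper subset $J\subsetneq\{1,\ldots,c\}$, let $S_J$ be the locus where exactly the coordinates indexed by $J$ vanish. Then
\[S\times \PP^{c-1}=\bigsqcup_J S_J,\qquad S_J\cong S\times\Gm^{c-1-|J|}.\]
Choose $i\notin J$. Let $Y_J$ be the open subset of the blow-up on which every $y_j=x_j/x_i$ is regular, and on which $y_j$ is invertible for $j\notin J$. There $S_J$ is cut out by $x_i$ and the $y_j$ with $j\in J$. By the chain rule,
\begin{equation}\label{eqblow}
    K_{Y_J/X}=(d-1)\dv(x_i)+\sum_{j\in J}(b_j-1)\dv(y_j).
\end{equation}
We obtain a chart $\cc_J$ with stratum $S_J$ and weights $d$ and $(b_j)_{j\in J}$. The chart $\cc_\varnothing$ has depth $d$, and its stratum is a prime divisor. Every other $\cc_J$ has depth greater than $d$. For $c=1$ the operation does nothing.

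\medskip
Under either operation, $\Val(\cc)$ is the disjoint union of the sets $\Val$ of the new charts. For blowing up, this follows from the valuative criterion of properness. Let $v_\cc$ be the order of vanishing along $S_\varnothing$.

\begin{lm}\label{lmmin}
    Every $v\in\Val(\cc)$ satisfies $A_X(v)\ge d(\cc)$, with equality if and only if $v=v_\cc$.
\end{lm}

\begin{proof}
    We have $v\in\Val(\cc_J)$ for some $J$, and then $v(x_i)\ge1$. So (\ref{eqchain}) and (\ref{eqblow}) give $A_X(v)\ge 1+(d-1)=d$, with equality for $v_\cc$. This proves the inequality for every chart.

    Suppose that $A_X(v)=d$. The inequality for $\cc_J$ forces $J=\varnothing$. If the center of $v$ were not the generic point of $S_\varnothing$, we could cut $\cc_\varnothing$ so that $v$ lies in a chart of depth greater than $d$, which is impossible. Hence the ring of $v$ dominates the ring of $v_\cc$, and $v=v_\cc$.
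\end{proof}

We next attach volumes to charts. For Section~\ref{seccoh} it is essential to keep track of the schemes on which a measure has to be defined.

Let $\mathcal C_n$ be the class of the following reduced schemes $Z$:
\begin{itemize}
    \item those with $\delta(Z)\le n-2$;
    \item the integral ones with $\delta(Z)=n-1$ that are ruled, i.e., birational to $Z_0\times\A^1$ for some $Z_0$.
\end{itemize}
This class is stable under passage to locally closed subsets. If the stratum of a chart lies in $\mathcal C_n$, so do all strata obtained from it by cutting or blowing up. Indeed, for $c\ge2$ the stratum $S_\varnothing$ is ruled, and the other $S_J$ have codimension at least $2$.

\begin{df}\label{dfmeasure}
    Let $\mathcal A$ be a $\Z[\LL^{\pm1}]$-module with an exhaustive increasing filtration $(F_m)_{m\in\Z}$ by subgroups, such that $\LL F_m=F_{m+1}$. A measure on $\mathcal C_n$ assigns to each isomorphism class $Z$ in $\mathcal C_n$ an element $\chi(Z)\in\mathcal A$ such that
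    \begin{enumerate}[(i)]
        \item $\chi(Z)=\chi(Z')+\chi(Z\setminus Z')$ for $Z'\subseteq Z$ closed;
        \item $\chi(Z\times\Gm)=(\LL-1)\chi(Z)$ whenever $Z$ and $Z\times\Gm$ lie in $\mathcal C_n$;
        \item $\chi(Z)\in F_{\delta(Z)}$.
    \end{enumerate}
\end{df}

The completion $\widehat{\mathcal A}=\varprojlim\mathcal A/F_m$, taken as $m\to-\infty$, is a module over $\Z((\LL^{-1}))$. Let $\widehat F_m$ be the kernel of $\widehat{\mathcal A}\to\mathcal A/F_m$. The element $[b]=1+\LL+\cdots+\LL^{b-1}$ is invertible in $\Z((\LL^{-1}))$, with inverse in $\LL^{1-b}\Z[[\LL^{-1}]]$. For a chart whose stratum lies in $\mathcal C_n$, we define
\[\vol(\cc)=\frac{\chi(S)}{[b_1]\cdots[b_c]}\in\widehat{\mathcal A}.\]

\begin{pp}\label{ppvol}
    We have $\vol(\cc)\in\widehat F_{n-d(\cc)}$. Cutting and blowing up preserve the total volume.
\end{pp}

\begin{proof}
    The first claim holds because $\delta(S)-\sum(b_i-1)=n-d(\cc)$. For cutting, use additivity and $[1]=1$. For blowing up, the identity $(\LL-1)[b]+1=\LL^b$ gives
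    \begin{align*}
        \sum_{J\subsetneq\{1,\ldots,c\}}\frac{(\LL-1)^{c-1-|J|}}{[d]\prod_{j\in J}[b_j]}
        &=\frac{1}{\LL^d-1}\Biggl(\prod_{j=1}^c\Bigl(\LL-1+\frac1{[b_j]}\Bigr)-\prod_{j=1}^c\frac1{[b_j]}\Biggr)\\
        &=\frac{1}{\LL^d-1}\cdot\frac{\LL^{b_1+\cdots+b_c}-1}{\prod_j[b_j]}=\frac1{\prod_j[b_j]}.
    \end{align*}
    Since $\chi(S_J)=(\LL-1)^{c-1-|J|}\chi(S)$, it follows that $\sum_J\vol(\cc_J)=\vol(\cc)$.
\end{proof}

\section{Comparing $K$-equivalent schemes}\label{secmatch}

Let $X$ and $X'$ be $K$-equivalent regular integral schemes with $\delta(X)=n$. We identify their function fields. Let $U$ be their largest common open subscheme, and put
\[D=X\setminus U,\qquad D'=X'\setminus U.\]

\begin{lm}\label{lmsame}
    A valuation $v$ has a center on $X$ if and only if it has one on $X'$, and then $A_X(v)=A_{X'}(v)$. Moreover, $\delta(D)\le n-2$ and $\delta(D')\le n-2$.
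\end{lm}

\begin{proof}
    Take $Y$ as in Definition~\ref{dfK}. By properness, having a center on $X$, on $Y$, or on $X'$ are equivalent conditions. In that case $v$ is a prime divisor on a model $Z$ that maps to $Y$. The pullbacks of $\omega_X$ and $\omega_{X'}$ to $Z$ are the same subsheaf of $\omega_Z$. Hence $K_{Z/X}=K_{Z/X'}$.

    Let $v$ be the valuation of a prime divisor of $X$, so that $A_{X'}(v)=1$. Let $c$ be the codimension of its center on $X'$. A regular system of parameters at this center defines a chart of depth $c$ that contains $v$. Lemma~\ref{lmmin} gives $c=1$. So the two local rings coincide, and the generic point of the divisor lies in $U$. The same argument applies to $X'$.
\end{proof}

From now on we write $A$ for $A_X=A_{X'}$. The following is the main technical result.

\begin{thr}\label{thrmatch}
    For every measure $\chi$ on $\mathcal C_n$, we have $\chi(D)-\chi(D')\in\bigcap_mF_m$.
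\end{thr}

\begin{proof}
    A \emph{packet} over $X$ is a finite family $\mathcal P$ of charts over $X$, with strata in $\mathcal C_n$, whose sets $\Val(\cc)$ are pairwise disjoint. We write $\Val(\mathcal P)$ for the union of these sets and $\vol(\mathcal P)$ for the sum of the volumes. Packets over $X'$ are defined in the same way.

    \medskip\noindent\textbf{Claim.} For every $d\ge1$, there are packets $\mathcal P$ over $X$ and $\mathcal P'$ over $X'$ such that
    \begin{enumerate}[(a)]
        \item all their charts have depth at least $d$;
        \item $\Val(\mathcal P)=\Val(\mathcal P')$;
        \item $\chi(D)-\chi(D')=\vol(\mathcal P)-\vol(\mathcal P')$ in $\widehat{\mathcal A}$.
    \end{enumerate}

    For $d=1$, decompose $D$ and $D'$ into strata of charts with all weights equal to $1$. These strata lie in $\mathcal C_n$ by Lemma~\ref{lmsame}, and the total volumes are $\chi(D)$ and $\chi(D')$. On both sides, the valuations that occur are those having a center on $X$, equivalently on $X'$, but none on $U$. This gives (b).

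    Suppose that $\mathcal P$ and $\mathcal P'$ satisfy the claim for $d$, and put
    \[V=\{v\in\Val(\mathcal P)\mid A(v)=d\}.\]
    By Lemma~\ref{lmmin}, the map $\cc\mapsto v_\cc$ is a bijection from the charts of depth exactly $d$ in $\mathcal P$ to $V$. By (b) and Lemma~\ref{lmsame}, the same is true for $\mathcal P'$. So the charts of depth $d$ come in finitely many pairs $(\cc,\cc')$ with $v_\cc=v_{\cc'}$.

    Take such a pair and blow up both charts. Among the new charts, only $\cc_\varnothing$ and $\cc'_\varnothing$ have depth $d$. Each of them has the single weight $d$. Their strata are prime divisors $S_\varnothing\subset Y_\varnothing$ and $S'_\varnothing\subset Y'_\varnothing$, and the local rings at the two generic points are both equal to the ring of $v_\cc$. Hence these points have open neighborhoods $Y^\circ$ and ${Y'}^\circ$ that are isomorphic, by an isomorphism inducing the identity on the function field. It identifies
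    \[T=S_\varnothing\cap Y^\circ\quad\text{with}\quad T'=S'_\varnothing\cap {Y'}^\circ,\]
    since these are the closures of the two generic points.

    Cut $\cc_\varnothing$ along $Y^\circ$ and $\cc'_\varnothing$ along ${Y'}^\circ$. The charts with strata $T$ and $T'$ contain the same valuations and have the same volume $\chi(T)/[d]$. We may therefore delete both of them without affecting (b) or (c). All the other charts that we have created have depth greater than $d$. By Proposition~\ref{ppvol}, the blow-ups and cuts do not affect (c), and they do not affect (b) either. Treating every pair in this way proves the claim for $d+1$.

    \medskip
    By (a), (c) and Proposition~\ref{ppvol}, the element $\chi(D)-\chi(D')$ maps to zero in $\mathcal A/F_{n-d}$. This holds for every $d$, as desired.
\end{proof}

\section{Counting points on regular models}\label{seczeta}

Let $K_0(\mathrm{Sch}_B)$ be the Grothendieck ring of $B$-schemes, and let $\LL=[\A^1_B]$. Filter $K_0(\mathrm{Sch}_B)[\LL^{-1}]$ by the subgroups $F_m$ generated by the classes $[Z]\LL^j$ with $\delta(Z)+j\le m$.

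\begin{thr}\label{thrzeta}
    Let $X$ and $X'$ be $K$-equivalent regular integral schemes. Then $[X]-[X']\in\bigcap_mF_m$. If $b\in B$ is a closed point with residue field $\F_{\!q}$, then
    \[\#X_b(\F_{\!q^r})=\#X'_b(\F_{\!q^r})\quad\text{for all } r\ge1.\]
\end{thr}

\begin{proof}
    The map $Z\mapsto[Z]$ is a measure, and $[X]-[X']=[D]-[D']$. So the first claim follows from Theorem~\ref{thrmatch}.

    For the second claim, take the group ring $\mathcal A=\Z[\C^\times]$, with basis $\langle\alpha\rangle$, and let $\LL$ act as $\langle q\rangle$. Let $F_m$ be spanned by the $\langle\alpha\rangle$ with $|\alpha|\le q^m$. Then $\bigcap_mF_m=0$. By the rationality of zeta functions \cite{Dw}, for each $B$-scheme $Z$ there is a unique element $\chi(Z)=\sum n_\alpha\langle\alpha\rangle$ such that
    \[\#Z_b(\F_{\!q^r})=\sum n_\alpha\alpha^r\quad\text{for all }r\ge1.\]
    The left side is $O(q^{r\delta(Z)})$. So the function $\sum n_\alpha\,\alpha t/(1-\alpha t)$ has no pole in the disc $|t|<q^{-\delta(Z)}$, which means that $\chi(Z)\in F_{\delta(Z)}$. The other two axioms of a measure are clear. Theorem~\ref{thrmatch} gives $\chi(D)=\chi(D')$, and hence $\chi(X)=\chi(X')$.
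\end{proof}

Taking the product over all closed points of $\Spec\Z$ completes the proof of Theorem~\ref{thrA}.

\begin{cor}
    Let $\X$ and $\X'$ be birational regular projective schemes over $\O$ with relatively nef canonical bundles. Then their special fibers have the same zeta function.
\end{cor}

\section{Comparing $p$-adic cohomology}\label{seccoh}

Now let $B=\Spec k$, with $k$ perfect of characteristic $p>0$. Let $\Chow(k)$ be the category of Chow motives with \emph{integral} coefficients. We write $h(P)$ for the cohomological motive of a smooth projective variety $P$, and $\LL$ for the Lefschetz motive.

Let $\mathcal K$ be the Grothendieck group of $\Chow(k)$ with respect to direct sums. Filter it by the subgroups $F_m$ generated by the classes of the motives $h(P)\otimes\LL^j$ with $j\in\Z$ and $\dim P+j\le m$. The filtration needs to be exhaustive, so we take $\mathcal A=\bigcup_mF_m\subseteq\mathcal K$.

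We use three facts about Voevodsky's category $\mathrm{DM}(k,\Z)$. None of them depends on resolution of singularities.
\begin{enumerate}[(1)]
    \item For a $k$-scheme $a\colon Z\to\Spec k$, let $M(Z)$ be the image of $a_!\mathbf 1$ under the exact monoidal functor $\mathrm{SH}(k)\to\mathrm{DM}(k,\Z)$. For $Z'\subseteq Z$ closed, there is a distinguished triangle
    \[M(Z\setminus Z')\longrightarrow M(Z)\longrightarrow M(Z')\longrightarrow M(Z\setminus Z')[1].\]
    Moreover $M(Z\times\A^1)\cong M(Z)\otimes\LL$, where $\LL=\Z(-1)[-2]$. For $P$ smooth and projective, $M(P)$ is the dual of the Voevodsky motive of $P$. These are parts of the six functor formalism \cite{Ay}, \cite[Section~2.4]{CD}.

    \item The assignment $h(P)\mapsto M(P)$ identifies $\Chow(k)$ with a full subcategory of $\mathrm{DM}(k,\Z)$. We have $\operatorname{Hom}(N,N'[i])=0$ for all Chow motives $N$, $N'$ and all $i>0$. See \cite[Section~6]{BV}. By duality, this comes down to the identities $H^{2r}(P,\Z(r))=\mathrm{CH}^r(P)$ and $H^{2r+i}(P,\Z(r))=0$ for $i>0$ \cite{Vo}.

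    \item Let $\mathcal S$ be the strictly full triangulated subcategory generated by $\Chow(k)$. By (2), it has a bounded weight structure with heart $\Chow(k)$, and the natural map $\mathcal K\to K_0(\mathcal S)$ is an isomorphism \cite[Theorems~4.3.2 and 5.3.1]{Bo}.
\end{enumerate}

It is not known whether $M(Z)$ lies in $\mathcal S$ for every $Z$. This is why Theorem~\ref{thrmatch} was stated for the class $\mathcal C_n$.

\begin{pp}\label{ppmeasure}
    Assume $(\mathrm{R}_{n-2})$. Then $M(Z)\in\mathcal S$ for all $Z\in\mathcal C_n$, and $\chi(Z)=[M(Z)]$ is a measure on $\mathcal C_n$ with values in $\mathcal A$.
\end{pp}

\begin{proof}
    We prove by induction on $e=\dim Z$ that $M(Z)\in\mathcal S$ and $[M(Z)]\in F_e$. Every scheme of dimension less than $e$ lies in $\mathcal C_n$. So by (1) and the induction hypothesis, we may remove or add closed subsets of dimension less than $e$. In particular, we may assume that $Z$ is integral, and we may replace it by any birational variety.

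    If $e\le n-2$, then $Z$ is birational to a smooth projective variety $P$ by assumption. If $e=n-1$, then $Z$ is ruled, so it is birational to $P=P_0\times\PP^1$ with $P_0$ smooth and projective of dimension $n-2$. In both cases $M(P)=h(P)$ lies in $\mathcal S$ and has class in $F_e$.

    This proves axiom (iii) of Definition~\ref{dfmeasure}. Axiom (i) follows from the triangle in (1). Axiom (ii) follows from the same triangle for $Z\times\{0\}\subset Z\times\A^1$.
\end{proof}

\begin{thr}\label{thrmot}
    Let $X$ and $X'$ be $K$-equivalent smooth projective varieties of dimension $n$ over $k$, and assume $(\mathrm{R}_{n-2})$. Then
    \[[h(X)]-[h(X')]\in\bigcap_mF_m\subseteq\mathcal K.\]
    Consequently, let $\Phi$ be an additive functor from $\Chow(k)$ to a Krull--Schmidt category. Suppose that, for some $m$, it kills every $h(P)\otimes\LL^j$ with $\dim P+j\le m$. Then $\Phi(h(X))\cong\Phi(h(X'))$.
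\end{thr}

\begin{proof}
    By Lemma~\ref{lmsame} and Proposition~\ref{ppmeasure}, $M(D)$ and $M(D')$ lie in $\mathcal S$. The triangle for $D\subset X$ then shows that $M(U)\in\mathcal S$. Hence, in $K_0(\mathcal S)=\mathcal K$,
    \[[h(X)]-\chi(D)=[M(U)]=[h(X')]-\chi(D').\]
    The first claim now follows from Theorem~\ref{thrmatch}.

    For an indecomposable object $I$ of the target category, the multiplicity of $I$ in $\Phi(N)$ is additive in $N$. It therefore defines a homomorphism $\mathcal K\to\Z$, which vanishes on $F_m$. So $\Phi(h(X))$ and $\Phi(h(X'))$ contain each indecomposable object with the same multiplicity.
\end{proof}

\begin{cor}\label{corcoh}
    Under the same assumptions, in particular whenever $n\le5$, the varieties $X$ and $X'$ have
    \begin{enumerate}[(i)]
        \item the same Hodge numbers;
        \item isomorphic $W$-modules $H^i_\crys$, and isomorphic $F$-crystals $H^i_\crys/\mathrm{torsion}$;
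        \item the same de Rham Betti numbers.
    \end{enumerate}
    In particular, the Hodge--de Rham spectral sequence degenerates at $E_1$ for $X$ if and only if it does for $X'$.
\end{cor}

\begin{proof}
    (i) Integral Chow correspondences act on Hodge cohomology, compatibly with composition \cite{CR}. So for each $(a,b)$ there is an additive functor $\Phi$ to finite-dimensional $k$-vector spaces with
    \[\Phi(h(P)\otimes\LL^j)=H^{b-j}(P,\Omega_P^{a-j}).\]
    It vanishes when $\dim P+j<a$, so Theorem~\ref{thrmot} applies.

    (ii) Integral cycle classes and Gysin maps \cite{Gr} give the action of Chow correspondences on crystalline cohomology, torsion included; this is the action used in \cite{ASS} and \cite{BCCO}. We get an additive functor
    \[\Phi(h(P)\otimes\LL^j)=H^{i-2j}_\crys(P/W)\]
    to finitely generated $W$-modules, which form a Krull--Schmidt category. It vanishes when $2(\dim P+j)<i$.

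    Modulo torsion, and with Frobenius multiplied by $p^j$, the functor takes values in the category of $W$-lattices in $F$-isocrystals. In this category idempotents split and endomorphism rings are finite $\Z_p$-algebras. So it is also a Krull--Schmidt category, and Theorem~\ref{thrmot} applies in both cases.

    (iii) This follows from (ii) and the exact sequence
    \[0\longrightarrow H^i_\crys/p\longrightarrow H^i_{\mathrm{dR}}\longrightarrow H^{i+1}_\crys[p]\longrightarrow0.\]
    Finally, degeneration at $E_1$ means that $\dim H^i_{\mathrm{dR}}=\sum_{a+b=i}h^b(\Omega^a)$ for all $i$.
\end{proof}

This proves Theorem~\ref{thrB}. We end by returning to smooth models over $\O$, the setting of \cite{Le}.

\begin{cor}
    Let $\X$ and $\X'$ be $K$-equivalent smooth projective schemes over $\O$, of relative dimension at most five and with connected fibers. Then their special fibers $X_0$ and $X_0'$ satisfy the conclusions of Corollary~\ref{corcoh}.
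\end{cor}

\begin{proof}
    By Lemma~\ref{lmsame}, the common open subscheme contains the generic points of $X_0$ and $X_0'$. Take $Y$ as in Definition~\ref{dfK}, and let $Y_0$ be the normalization of the strict transform of $X_0$ in $Y$. It maps properly and birationally to both $X_0$ and $X_0'$. The canonical bundles of $\X$ and $\X'$ restrict to those of $X_0$ and $X_0'$. Pulling back the isomorphism $\phi^*\omega_\X\cong{\phi'}^*\omega_{\X'}$ to $Y_0$ shows that $X_0$ and $X_0'$ are $K$-equivalent.
\end{proof}

\begin{rmk}
    Read in the other direction, Theorem~\ref{thrB} restricts possible counterexamples. Suppose that two birational Calabi--Yau $n$-folds in characteristic $p$ have different Hodge numbers or different crystalline torsion. Then $n\ge6$, and some variety of dimension at most $n-2$ is not birational to any smooth projective variety.
\end{rmk}

\end{document}
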